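# From Many-Body Quantum Dynamics to the Vlasov–Poisson Equation below the Scale $\hbar=N^{-1/2}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the three-dimensional Vlasov–Poisson equation from the $N$-body Schrödinger equation with the exact Coulomb or gravitational interaction, on arbitrary bounded time intervals, when
$$N^{-2/3}(\log N)^6\ll\hbar\le N^{-1/3}.$$
The particles obey Maxwell–Boltzmann statistics, and the marginals converge in trace norm with an explicit rate. The range crosses the threshold $\hbar=N^{-1/2}$, below which the cubic part of the fluctuation dynamics is no longer a small perturbation. We keep this part and approximate the purified $N$-body state in norm by a non-Gaussian dynamics of polaron type. This dynamics is controlled by counting excitations with a weight that depends on their phase-space frequency.

# Part I. Introduction

## 1. Background

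### 1.1. The Equations

Consider $N$ quantum particles in $\mathbb R^3$ with Hamiltonian
$$H_N=-\frac{\hbar^2}{2}\sum_{i=1}^N\Delta_{x_i}+\frac1N\sum_{i<j}V(x_i-x_j),\qquad V(x)=\frac{\kappa}{|x|},$$
where $\kappa\in\mathbb R$ has either sign. Their density operator has trace one and solves
$$i\hbar\,\partial_t\rho_N=[H_N,\rho_N].\tag{1.1}$$
We write $\rho_{N:j}$ for its partial trace over the last $N-j$ particles. For large $N$ and small $\hbar$, the expected limit is the Vlasov–Poisson equation
$$\partial_tf+v\cdot\nabla_xf-\nabla(V*\rho_f)\cdot\nabla_vf=0,\qquad \rho_f=\int f\,dv.\tag{1.2}$$

### 1.2. Mean-Field and Semiclassical Scalings

Three sizes of $\hbar$ have a particular meaning.

- At $\hbar=N^{-1/3}$, the de Broglie wavelength equals the mean distance between particles. For smaller $\hbar$ the gas is non-degenerate.
- At $\hbar=N^{-1/2}$, the fluctuations of the potential, which have size $N^{-1/2}$, change the phase of each particle by an amount of order one. For smaller $\hbar$ they cannot be treated as a perturbation of the mean-field evolution.
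- At $\hbar=N^{-1}$, a typical binary collision ceases to be in the Born regime. For smaller $\hbar$ one meets the hard collisions of the classical problem.

This paper enters the region between the second and third thresholds.

### 1.3. State of the Art

**1.3.1. The classical limit $N\to\infty$.** The derivation of (1.2) from Newton's equations is open in dimension three. It is known with a cutoff at distances slightly above $N^{-1/3}$ [LP17] or $N^{-5/12}$ [FP25]. Bresch, Duerinckx and Jabin [BDJ24] treat locally square-integrable forces, and Duerinckx and Jabin [DJ26] reach the two-dimensional Coulomb force. Nam and Nguyen [NN26] treat sub-Coulomb forces in dimension three with a vanishing noise. See [FW26] for the Coulomb force with a fixed noise.

**1.3.2. Iterated limits.** For the Coulomb potential, one can first let $N\to\infty$ at fixed $\hbar$ [EY01, RS09], and then let $\hbar\to0$ in the Hartree equation [LP93, LS23].

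**1.3.3. Combined limits.** For regular potentials, the combined limit goes back to [NS81, Sp81]. It holds with no relation between $N$ and $\hbar$ [GMP03, GMP16, GP17]; see also [GLW26]. For the repulsive Coulomb potential, Golse and Paul [GP22] treat monokinetic data. The fermionic Coulomb result of [PRSS17] assumes a semiclassical structure of the Hartree–Fock solution.

The closest work is that of Chong, Lafleche and Saffirio [CLS24]. They derive the Vlasov equation for fermionic mixed states and potentials $|x|^{-a}$ with $a<1/2$, locally in time, when $N^{-1/2}\ll\hbar\lesssim N^{-1/3}$. For $a=1$ they need either a cutoff or times $t\ll\hbar^{1/2}$. They suggest that the condition $N\hbar^2\to\infty$ may be an artefact of their proof. We know of no earlier derivation of (1.2), for non-monokinetic data and the exact interaction, along sequences with $N\hbar^2\to0$.

## 2. Main Results

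Let $g^{\rm in}\in C_c^\infty(\mathbb R^6)$ be real-valued with $\|g^{\rm in}\|_{L^2}=1$. Equation (1.2) with datum $(g^{\rm in})^2$ has a global smooth solution $f$, whose support is bounded on bounded time intervals [Pf92, Sc91]. Transporting $g^{\rm in}$ along its characteristics gives a smooth function $g$ with $f=g^2$. Let $\varphi(t)$ be the operator with kernel
$$\varphi(t,x,y)=(2\pi\hbar)^{-3/2}\int g\big(t,\tfrac{x+y}2,v\big)\,e^{iv\cdot(x-y)/\hbar}\,dv .$$
It is self-adjoint with Hilbert–Schmidt norm one. Hence $\gamma(t)=\varphi(t)^2$ is a density operator, and it is a quantization of $f(t)$.

**Theorem 2.1 (Combined mean-field and semiclassical limit).** *Let $T>0$. There exists $C$, depending only on $\kappa$, $g^{\rm in}$ and $T$, with the following property. Let $N\ge2$ and $0<\hbar\le N^{-1/3}$, and let $\rho_N$ solve (1.1) with $\rho_N(0)=\gamma(0)^{\otimes N}$. Then for all $t\in[0,T]$ and $j\le N$,*
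$$\operatorname{Tr}\big|\rho_{N:j}(t)-\gamma(t)^{\otimes j}\big|\le C\sqrt j\;\frac{(\log N)^6}{N^{2/3}\hbar}.\tag{2.1}$$
*Moreover, with $p=-i\hbar\nabla$, for all $\sigma,s\in\mathbb R^3$,*
$$\Big|\operatorname{Tr}\big(\rho_{N:1}(t)\,e^{i(\sigma\cdot x+s\cdot p)}\big)-\iint f(t)\,e^{i(\sigma\cdot x+s\cdot v)}\,dx\,dv\Big|\le C\frac{(\log N)^6}{N^{2/3}\hbar}+C\hbar(|\sigma|+|s|).\tag{2.2}$$

**Remark 2.2.** By (2.2), the Wigner transform of $\rho_{N:1}$ converges weakly to $f$ when $\hbar=N^{-\alpha}$ with $1/3\le\alpha<2/3$. The main point is the range $\alpha\ge1/2$. At the endpoint $\hbar=N^{-2/3}$, the de Broglie wavelength equals the smallest distance between $N$ independent points.

**Remark 2.3 (Statistics).** As in [GMP16, GP17], the state $\gamma^{\otimes N}$ is permutation invariant but is not supported on antisymmetric functions. The theorem does not cover the spinless fermionic states of [CLS24].

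**Remark 2.4 (What remains open).** We expect convergence whenever $N\hbar\to\infty$, but we do not reach this range. The theorem does not settle the classical problem.

## 3. The Strategy and the General Result

We set
$$\theta=\frac1{N^{2/3}\hbar},\qquad \lambda=N^{1/3},\qquad \ell=\sqrt{\theta\lambda},\qquad M=(\log N)^2,\qquad \Lambda=N^{20}.$$
We assume that $N$ is large and that $\theta M^3\le1$, since otherwise Theorem 2.1 is trivial. We will repeatedly use
$$\frac1\lambda\le\theta\le1,\qquad 1\le\ell^2\le\lambda\le\frac1\hbar=\theta\lambda^2,\qquad \frac1{N\hbar}=\frac\theta\lambda,\qquad \frac1{N\hbar^2}=\theta\ell^2 .\tag{3.1}$$
All estimates are uniform in $t\in[0,T]$. An inequality containing $C_n$ holds for every $n$, and $O(N^{-\infty})$ means $O(N^{-n})$ for every $n$.

### 3.1. State Purification and Frequency Variables

As in [BJPSS16, CLS24], we replace the mixed state by a vector. Let $\mathfrak h=L^2(\mathbb R^3_x\times\mathbb R^3_y)$. The kernel of
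$$\Psi_N(t)=e^{-itH_N/\hbar}\,\varphi(0)^{\otimes N}e^{itH_N/\hbar}$$
is a symmetric unit vector of $\mathfrak h^{\otimes N}$, and $\rho_N=\Psi_N\Psi_N^*$. It solves $i\hbar\,\partial_t\Psi_N=(H_N^x-H_N^y)\Psi_N$.

Write $V=\int\hat V(\zeta)e^{i\zeta\cdot x}d\zeta$, so that $\hat V=\kappa/(2\pi^2|\zeta|^2)$. Let $V_\Lambda$ be the part of this integral with $|\zeta|\le\Lambda$. Then $|V_\Lambda|\le C\min(|x|^{-1},\Lambda)$. This cutoff is only a tool of the proof and is removed in Lemma 7.2. With $V_\Lambda$ in place of $V$, the generator is
$$L_N=\sum_i(h_0)_i+\frac1N\sum_{i<j}w_{ij},\qquad h_0=-\frac\hbar2(\Delta_x-\Delta_y),\qquad w_{12}=\frac{V_\Lambda(x_1-x_2)-V_\Lambda(y_1-y_2)}\hbar .$$

Put $x=X+\hbar\eta/2$ and $y=X-\hbar\eta/2$, and take the Fourier transform in $X$, with dual variable $\xi$. This identifies $\mathfrak h$ unitarily with $L^2(dk)$, where $k=(\xi,\eta)$. We call $k$ the *frequency*, and write $k\pm\zeta=(\xi\pm\zeta,\eta)$. In these variables:

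- $\varphi(k)=(2\pi)^{-3}\iint g\,e^{-i\xi\cdot X+iv\cdot\eta}\,dX\,dv$ does not depend on $\hbar$, and $|\varphi(k)|\le C_n\langle k\rangle^{-n}$.
- $h_0=-i\,\xi\cdot\nabla_\eta$.
- $e^{i\zeta\cdot x}$ and $e^{i\zeta\cdot y}$ map $\phi(k)$ to $e^{\pm i\hbar\zeta\cdot\eta/2}\phi(k-\zeta)$.
- $e^{is\cdot p}$, with $p=-i\hbar\nabla_x$, maps $\phi(k)$ to $e^{i\hbar s\cdot\xi/2}\phi(\xi,\eta+s)$.

Consequently
$$(w\phi)(k_1,k_2)=\int\omega(\zeta,\eta_1-\eta_2)\,\phi(k_1-\zeta,k_2+\zeta)\,d\zeta,\qquad \omega(\zeta,\eta)=\frac{2i}\hbar\hat V_\Lambda(\zeta)\sin\frac{\hbar\zeta\cdot\eta}2,$$
and
$$|\omega(\zeta,\eta)|\le C\min\Big(\frac{|\eta|}{|\zeta|},\frac1{\hbar|\zeta|^2}\Big).\tag{3.2}$$

### 3.2. Excitations

Let $\Pi=|\varphi\rangle\langle\varphi|$ and $q=1-\Pi$ on $\mathfrak h$. Let $\varrho(x)=\int|\varphi(x,y)|^2dy$, and define
$$\bar w=\frac{V_\Lambda*\varrho(x)-V_\Lambda*\varrho(y)}\hbar,\qquad \tilde w=w-\bar w_1-\bar w_2,\qquad h=h_0+\frac{N-1}N\,\bar w .$$
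Then $L_N=\sum_ih_i+\frac1N\sum_{i<j}\tilde w_{ij}$. Since $\langle\varphi,\bar w\varphi\rangle=0$, we have $\Pi_1\tilde w\Pi_1=\Pi_2\tilde w\Pi_2=0$.

The residual $e=h\varphi-i\partial_t\varphi$ is orthogonal to $\varphi$. Indeed $\langle\varphi,h\varphi\rangle$ is proportional to a trace of the form $\operatorname{Tr}(\varphi[H,\varphi])$, which vanishes, and $\langle\varphi,\partial_t\varphi\rangle=\iint g\,\partial_tg=0$. So the self-adjoint operator $R=|e\rangle\langle\varphi|+|\varphi\rangle\langle e|$ satisfies $i\partial_t\varphi=(h-R)\varphi$.

Let $\mathcal F$ be the bosonic Fock space over $\mathfrak h$, with vacuum $\Omega$ and number operator $\mathcal N$. Write $a^j\psi=(a_{k_1}\cdots a_{k_j}\psi)\in\mathfrak h^{\otimes j}\otimes\mathcal F$. For $B:\mathfrak h^{\otimes i}\to\mathfrak h^{\otimes j}$, define the Wick monomial $\mathbf W(B)$ by
$$\langle\phi,\mathbf W(B)\psi\rangle=\langle a^j\phi,B\,a^i\psi\rangle .$$
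For $i=j=1$ this is $d\Gamma(B)$. Vectors of $\mathfrak h^{\otimes j}$ correspond to $i=0$.

Following Lewin, Nam and Schlein [LNS15], define the contraction
$$\mathcal I_t\psi=\sum_{n\le N}\frac{a^*(\varphi(t))^{N-n}}{\sqrt{(N-n)!}}\,q^{\otimes n}\psi_n\in\mathfrak h^{\otimes N}.$$
It satisfies
$$(i\partial_t-L_N)\,\mathcal I_t\psi=\mathcal I_t\,(i\partial_t-\mathcal L_N)\psi,\tag{3.3}$$
where, with $s_j=(1-(\mathcal N+j)/N)_+^{1/2}$,
$$\begin{aligned}\mathcal L_N={}&d\Gamma(h-R)+d\Gamma(K_1)s_0^2+\frac1{2N}\mathbf W(q^{\otimes2}\tilde w\,q^{\otimes2})\\&+\Big[a^*(\sqrt Ne)s_0+\tfrac12\mathbf W(K_2)s_0s_1+\mathbf W(Y_0)s_0+{\rm h.c.}\Big].\end{aligned}$$
The kernels are
$$\langle\phi',K_1\phi\rangle=\langle q\phi'\otimes\varphi,\,w\,\varphi\otimes q\phi\rangle,\qquad K_2=q^{\otimes2}w\,\varphi^{\otimes2},\qquad Y_0\phi=N^{-1/2}q^{\otimes2}\tilde w(q\phi\otimes\varphi).$$

To check (3.3), note first that the propagator of $h-R$ transports $\varphi$. Hence $\mathcal I_t$ intertwines $i\partial_t-d\Gamma(h-R)$ with $i\partial_t-\sum_i(h-R)_i$. In the remaining operator $\sum_iR_i+\frac1N\sum_{i<j}\tilde w_{ij}$, insert $1=\Pi+q$ in every slot. Terms with $\Pi$ on both sides of one slot vanish. In the other terms, the operators $a(\varphi)$ and $a^*(\varphi)$ produce the factors $\sqrt N s_j$.

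### 3.3. The Effective Dynamics

Define $Y:\mathfrak h\to\mathfrak h^{\otimes2}$ by $Y\phi=N^{-1/2}q_2\,w(\phi\otimes\varphi)$, that is,
$$Y=\frac1{\sqrt N\hbar}\int\hat V_\Lambda(\zeta)\Big(e^{i\zeta\cdot x}\otimes q\,e^{-i\zeta\cdot x}\varphi-e^{i\zeta\cdot y}\otimes q\,e^{-i\zeta\cdot y}\varphi\Big)d\zeta .\tag{3.4}$$
Let $Y_\le$ be the part of the integral with $|\zeta|\le\lambda$, and let $Y_>=Y-Y_\le$. Introduce the weights
$$m_0(k)=\frac{\langle k\rangle^2}{\ell^2+\langle k\rangle^2},\qquad m=\Big(2-\frac{\xi\cdot\eta}{\langle k\rangle\langle\eta\rangle}\Big)m_0,\qquad d=\frac{\langle k\rangle}{\langle\eta\rangle^3}\,m_0,$$
and set $\mathcal M=d\Gamma(m)$, $\mathcal D=d\Gamma(d)$ and $P=\mathbf 1(\mathcal M\le M)$.

The effective dynamics is
$$i\partial_t\psi=\big(d\Gamma(h)+P\mathcal VP\big)\psi,\qquad \psi(0)=\Omega,\tag{3.5}$$
where
$$\mathcal V=d\Gamma(K_1-R)+\Big[a^*(\sqrt Ne)+\tfrac12\mathbf W(K_2)+\mathbf W(Y_\le)+{\rm h.c.}\Big].$$
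Since $m\ge1/(2\ell^2)$, the solution stays in the subspace
$$\mathcal N\le2\ell^2M .\tag{3.6}$$
On this subspace, the generator is $d\Gamma(h_0)$ plus a bounded operator that is continuous in time. So (3.5) has a unique solution, and $\|\psi\|=1$.

### 3.4. The General Result

**Theorem 3.1 (Norm approximation).** *In the setting of Theorem 2.1, if $N$ is large and $\theta M^3\le1$, then*
$$\sup_{t\in[0,T]}\|\Psi_N(t)-\mathcal I_t\psi(t)\|\le C\theta M^3 .$$

Here is the heuristic picture. The kernel $K_2$ creates about one excitation in each dyadic range of frequencies up to $1/\hbar$; this is the Coulomb logarithm. Through the cubic term, an excitation of frequency $1/\hbar$ emits about $1/(N\hbar^2)$ further excitations. A Grönwall estimate for $\mathcal N$ therefore requires $N\hbar^2\gtrsim1$.

However, almost all the emitted excitations have frequency below $\ell$, and such excitations emit almost nothing. The weight $m_0$ discounts them, so that $\mathcal M$ remains logarithmic even when $\mathcal N$ is a power of $N$.

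The proof has three steps.

1. The prefactor in $m$ decreases along the free flow $\dot\eta=\xi$. This yields a dissipation $\mathcal D$ that absorbs the singular creation terms (Section 5).
2. A local smoothing estimate controls collisions between two excitations of frequency above $\lambda$, which we call *hard* (Section 6).
3. Every other term of $\mathcal L_N$ that is absent from (3.5) is small in norm (Section 7).

The first step is a commutator form of velocity averaging, in the spirit of [JLT22]. The second is modelled on the estimate of Kato and Yajima [KY89]. Averaging and Morawetz estimates were used for the classical dual hierarchy in [DJ26, NN26]. Truncating the fluctuation dynamics in the number of excitations goes back to [RS09]. Polaron dynamics were derived for an impurity in a condensate in [LP22]; here the hard excitations play the role of the impurities.

# Part II. Estimates on the Effective Dynamics

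## 4. Preliminary Inequalities

**Lemma 4.1.** *We have $m_0\le m\le3m_0$ and*
$$\frac1m\le1+\frac{\ell^2}{\langle k\rangle^2},\qquad m(k)\le C\langle k-k'\rangle^2m(k'),\qquad |\nabla_\xi m|\le\frac{Cm}{\langle k\rangle},\tag{4.1}$$
$$\xi\cdot\nabla_\eta m\le5m-d .\tag{4.2}$$

*Proof.* The bounds (4.1) follow directly from the definition. For (4.2), use $|\xi\cdot\nabla_\eta m_0|\le m_0$ together with
$$\xi\cdot\nabla_\eta\frac{\xi\cdot\eta}{\langle k\rangle\langle\eta\rangle}=\frac{|\xi|^2\langle\eta\rangle^2-(\xi\cdot\eta)^2}{\langle k\rangle\langle\eta\rangle^3}-\frac{(\xi\cdot\eta)^2}{\langle k\rangle^3\langle\eta\rangle}\ge\frac{|\xi|^2}{\langle k\rangle\langle\eta\rangle^3}-1\ge\frac{\langle k\rangle}{\langle\eta\rangle^3}-2 .\qquad\square$$

For nonnegative functions $\mu_1,\dots,\mu_j$ of $k$, we have
$$\|(\mu_1\otimes\dots\otimes\mu_j)^{1/2}a^j\psi\|^2\le\langle\psi,d\Gamma(\mu_1)\cdots d\Gamma(\mu_j)\psi\rangle .\tag{4.3}$$
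For $B:\mathfrak h^{\otimes i}\to\mathfrak h^{\otimes j}$, define the weighted operator norm
$$\|B\|_m=\big\|(m^{-1/2})^{\otimes j}B\,(m^{-1/2})^{\otimes i}\big\|.$$
By (4.3),
$$|\langle\phi,\mathbf W(B)\psi\rangle|\le\|B\|_m\,\|\mathcal M^{j/2}\phi\|\,\|\mathcal M^{i/2}\psi\| .\tag{4.4}$$
The operator $\mathbf W(B)$ increases $\mathcal M$ by at most $3j$. Hence
$$\|\mathbf W(B)P\|\le CM^{(i+j)/2}\|B\|_m .\tag{4.5}$$
Also, $\|m^{-1/2}\varphi\|\le C\ell$ and $\|m^{1/2}\varphi\|\le C/\ell$. So composing with $\Pi$ or $q$ increases $\|B\|_m$ by at most a constant factor.

**Lemma 4.2 (Kernels).** *The following bounds hold:*
$$\sqrt N\,|e(k)|\le C_n\langle k\rangle^{-n},\qquad |K_1(k,k')|+|R(k,k')|\le C_n\langle k-k'\rangle^{-n},\tag{4.6}$$
$$|K_2(k_1,k_2)|\le C_n\frac{\langle\xi_1+\xi_2\rangle^{-n}\langle\eta_1\rangle^{-n}\langle\eta_2\rangle^{-n}}{\langle\xi_1\rangle\langle\hbar\xi_1\rangle}.\tag{4.7}$$
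*Moreover $(\bar w\phi)(k)=\int b(\zeta,\eta)\phi(k-\zeta)\,d\zeta$ and $(Y\phi)(k_1,k_2)=\int c(\zeta,\eta_1,k_2)\phi(k_1-\zeta)\,d\zeta$, where*
$$|b|\le C_n\min\Big(\frac{\langle\eta\rangle}{|\zeta|},\frac1{\hbar|\zeta|^2}\Big)\langle\zeta\rangle^{-n},\qquad |c|\le\frac{C_n}{\sqrt N}\min\Big(\frac{\langle\eta_1\rangle}{|\zeta|},\frac1{\hbar|\zeta|^2}\Big)\langle k_2+\zeta\rangle^{-n}.\tag{4.8}$$

*Proof.* The kernel $|\varphi(x,y)|^2$ is symmetric in $x$ and $y$. Therefore
$$\int\varrho\,e^{-i\zeta\cdot x}dx=\int\overline{\varphi(k)}\,\varphi(k+\zeta)\cos\frac{\hbar\zeta\cdot\eta}2\,dk .$$
This is $O(\langle\zeta\rangle^{-n})$, and it differs from $\int\rho_fe^{-i\zeta\cdot x}dx$ by $O(\hbar^2\langle\zeta\rangle^{-n})$. Together with (3.2), the first fact gives the bound on $b$.

The transport equation for $g$ is the equation $i\partial_t\varphi=h\varphi$ with the following replacements: $\frac2\hbar\sin(\hbar\zeta\cdot\eta/2)$ by $\zeta\cdot\eta$, $\varrho$ by $\rho_f$, and $\frac{N-1}NV_\Lambda$ by $V$. Hence $|e|\le C_n(\hbar^2+N^{-1})\langle k\rangle^{-n}$. This gives the bounds on $e$ and $R$.

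Before projection by $q$, the kernels of $K_1$, $K_2$ and $Y$ are given by
$$\int\overline{\varphi(k'-\zeta)}\,\omega\,\varphi(k-\zeta)\,d\zeta,\qquad \int\omega\,\varphi(k_1-\zeta)\varphi(k_2+\zeta)\,d\zeta,\qquad N^{-1/2}\omega\,\varphi(k_2+\zeta).$$
The stated bounds follow from (3.2) and the decay of $\varphi$. Each factor $\Pi$ integrates one variable against $\varphi$ and produces a term obeying the same bound. $\square$

We record two consequences. First, since $\int\langle\xi\rangle^{-3}\langle\hbar\xi\rangle^{-2}d\xi\le C\log N$,
$$\iint\frac{m(k_1)+m(k_2)}{d(k_1)}\,|K_2|^2\,dk_1dk_2\le C\log N .\tag{4.9}$$
Second, if $\mu$ is a function with $|\nabla_\xi\mu|\le Cm/\langle k\rangle$, then (4.1) and (4.8) give
$$|b(\zeta,\eta)|\,|\mu(k)-\mu(k-\zeta)|\le C_n\langle\zeta\rangle^{-n}\sqrt{m(k)m(k-\zeta)} .\tag{4.10}$$

We estimate cubic kernels by Minkowski's inequality. For fixed $\eta_1$, an operator
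$$\phi\mapsto\int c'(\zeta,k_1,k_2)\,\phi(k_1-\zeta)\,d\zeta$$
has squared norm at most
$$\int\Big(\int\sup_{\xi_1}|c'|\,d\zeta\Big)^2dk_2 .\tag{4.11}$$

**Lemma 4.3 (The cubic term).** *We have $\|Y\|_m\le C\ell^2$ and*
$$\|Y\min(1,\ell/\langle\eta\rangle)\|_m+\|Y_>\|_m+\|Y_0-Y\|_m\le C\theta .\tag{4.12}$$
*The first term in (4.12) obeys the same bound if $c$ is replaced by $|c|$.*

*Proof.* The variable $\eta_1=\eta$ is conserved, so we fix it. One of $\xi_1$ and $\xi_1-\zeta$ has modulus at least $|\zeta|/2$. Therefore
$$\frac1{m(k_1)m(k_1-\zeta)}\le C\Big(1+\frac{\ell^2}{\langle\eta\rangle^2}\Big)\Big(1+\frac{\ell^2}{\langle\zeta\rangle^2}\Big).$$
By (4.8) and (4.11), the squared weighted norm at this value of $\eta$ is at most
$$\frac CN\big(\langle\eta\rangle^2+\ell^2\big)\int\frac{(1+\ell^2\langle\xi\rangle^{-2})^2}{\langle\xi\rangle^2\langle\hbar\xi\rangle^2}\,d\xi\le\frac CN\big(\langle\eta\rangle^2+\ell^2\big)\big(\hbar^{-1}+\ell^4\big)\le C\theta^2\Big(1+\frac{\langle\eta\rangle^2}{\ell^2}\Big).$$
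This bounds the first term of (4.12). It also bounds $Y$ and $Y_>$ on the set $\langle\eta\rangle\le\ell$.

If $\langle\eta\rangle\ge\ell$, the weights of the first particle are of order one. The second bound in the minimum (4.8) then gives the squared norms
$$\frac C{N\hbar^2}\int\frac{1+\ell^2\langle\xi\rangle^{-2}}{\langle\xi\rangle^4}\,d\xi\le C\theta\ell^4\quad\text{for }Y,\qquad \frac C{N\hbar^2\lambda}=C\theta^2\quad\text{for }Y_> .$$

Finally,
$$Y_0\phi=q_1\big(Yq\phi-N^{-1/2}q\phi\otimes\bar w\varphi\big).$$
Since $\varphi$ decays rapidly, the first term of (4.12) controls $\|Y\Pi\|_m$ and $\|\Pi_1Y\|_m$. The term containing $\bar w\varphi$ has weighted norm at most $CN^{-1/2}\ell^3=C\theta^{3/2}$. $\square$

## 5. The Weighted Number of Excitations

We write $\langle\,\cdot\,\rangle_t$ for expectations in $\psi(t)$.

**Proposition 5.1.** *The solution of (3.5) satisfies*
$$\|\mathbf 1(\mathcal M>M/2)\psi(t)\|=O(N^{-\infty}),\qquad \int_0^T\langle(1+\mathcal M)^2\mathcal D\rangle_t\,dt\le CM^3 .$$

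*Proof.* Let $F(s)=(1+s)^3$, or $F(s)=e^{\tau s}$ with $0<\tau\le1$. We claim that
$$\frac d{dt}\langle F(\mathcal M)\rangle_t\le\big\langle F'(\mathcal M)\big(C\mathcal M+C\log N-\tfrac12\mathcal D\big)\big\rangle_t .\tag{5.1}$$
The differentiation is justified because $\psi$ stays in the domain of $d\Gamma(\langle\xi\rangle)$. Indeed, $\xi$ commutes with $h_0$ and $P$, and the other terms change $\xi$ by amounts with rapidly decaying tails.

By (4.2), the term $d\Gamma(h_0)$ contributes at most $\langle F'(\mathcal M)(5\mathcal M-\mathcal D)\rangle_t$.

Every other term is a Wick monomial $\mathbf W(B)$, possibly surrounded by $P$. Its kernel changes $\mathcal M$ by the amount $\Delta m$, the sum of the outgoing weights minus the sum of the incoming ones. Here $|\Delta m|\le6$, and
$$|F(s)-F(s')|\le C|s-s'|\sqrt{F'(s)F'(s')}\qquad\text{for }|s-s'|\le6 .$$
Set $\phi=F'(\mathcal M)^{1/2}|\psi|$, with the modulus taken in the frequency variables. The contribution of $\mathbf W(B)$ is then at most
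$$C\big\langle\phi,\mathbf W(|\Delta m|\,|B|)\phi\big\rangle,$$
with $P\phi$ in place of $\phi$ for the terms of $\mathcal V$. Since $P$ commutes with $\mathcal M$ and $\mathcal D$, the projection can be dropped from the final bounds.

**Step 1. Regular terms.** By (4.1), (4.6) and (4.10), the kernels $|\Delta m||B|$ associated with $\bar w$ and $K_1-R$ have bounded weighted norm. So does the one associated with $\sqrt Ne$. By (4.4), these terms contribute at most $C\langle\phi,(\mathcal M+1)\phi\rangle$.

**Step 2. Pair creation.** By symmetry it suffices to treat $B(k_1,k_2)=m(k_1)|K_2(k_1,k_2)|$. Put $B_k=B(k,\cdot)$. The Cauchy–Schwarz inequality and the commutation relations give
$$\langle\phi,\mathbf W(B)\phi\rangle=\int\langle a_k\phi,a^*(B_k)\phi\rangle\,dk\le\|\mathcal D^{1/2}\phi\|\Big(\int\frac{\|B_k\|^2\|\phi\|^2+\|a(B_k)\phi\|^2}{d(k)}\,dk\Big)^{1/2}.$$
The first part of the last integral is at most $C\log N\,\|\phi\|^2$, by (4.9). By (4.7) and Schur's test, the kernel $d(k_1)^{-1/2}B(k_1,k_2)m(k_2)^{-1/2}$ defines a bounded operator. So the second part is at most $C\|\mathcal M^{1/2}\phi\|^2$. The contribution of pair creation is thus at most
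$$\big\langle\phi,\big(\tfrac14\mathcal D+C\mathcal M+C\log N\big)\phi\big\rangle .$$

**Step 3. The cubic term.** On the set $\langle\eta_1\rangle\le\ell$, Lemma 4.3 and (4.4) bound the contribution by $C\theta\sqrt M\,\|\mathcal M^{1/2}\phi\|^2$.

On the set $\langle\eta_1\rangle\ge\ell$, both $m(k_1)$ and $m(k_1-\zeta)$ are at least $1/2$. Also $|\Delta m|\le m(k_2)+C|\zeta|/\langle\eta_1\rangle$. The two bounds in (4.8) then give
$$|\Delta m|\,|c|\le\frac{C_n}{\sqrt N}\Big(\frac{m(k_2)}{\hbar|\zeta|^2}+1\Big)\langle k_2+\zeta\rangle^{-n},\qquad|\zeta|\le\lambda .$$
We divide this kernel by $d(k_2)^{1/2}$ and apply (4.11). The resulting squared norm is at most
$$\begin{aligned}&\frac C{N\hbar^2}\int\frac{m_0(\xi,0)}{\langle\xi\rangle^5}\,d\xi+\frac CN\int\frac{\langle\xi/\lambda\rangle^{-4}}{m_0(\xi,0)\langle\xi\rangle}\,d\xi\\&\qquad\le\frac{C\log N}{N\hbar^2\ell^2}+C\,\frac{\lambda^2+\ell^2\log N}N\le C\theta\log N .\end{aligned}$$
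By (4.3), the contribution is at most
$$C\sqrt{\theta\log N}\,\|(\mathcal M\mathcal D)^{1/2}P\phi\|\,\|\mathcal M^{1/2}P\phi\|\le\big\langle\phi,\big(\tfrac14\mathcal D+C\theta M\log N\,\mathcal M\big)\phi\big\rangle .$$
Since $\theta M^3\le1$, this completes the proof of (5.1).

**Step 4. Conclusion.** Take $F(s)=e^{\tau(t)s}$ with $\tau(t)=e^{-Ct}$. The derivative of $\tau$ cancels the term $C\mathcal M$ in (5.1). Grönwall's lemma then gives $\langle e^{\tau(t)\mathcal M}\rangle_t\le N^C$. As $M=(\log N)^2$, the first assertion follows, and so does $\langle\mathcal M^j\rangle_t\le C_jM^j$. Integrating (5.1) with $F(s)=(1+s)^3$ gives the second assertion. $\square$

All interaction terms have norm at most $N^C$ on the subspace (3.6), and $\mathcal V$ maps $\{\mathcal M\le M/2\}$ into $\{\mathcal M\le M\}$. Therefore
$$i\partial_t\psi=\big(d\Gamma(h)+\mathcal V\big)\psi+O(N^{-\infty}).\tag{5.2}$$

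## 6. Collisions between Hard Excitations

Fix a smooth function $\chi(k)\in[0,1]$, obtained by rescaling a fixed profile by $\lambda$, with $\chi=0$ for $|k|\le4\lambda$ and $\chi=1$ for $|k|\ge8\lambda$. Put
$$G(t)=\chi_1\chi_2\,a^2\psi(t).$$
By (4.3) and Proposition 5.1, $\|G\|\le CM$.

**Proposition 6.1.** *We have*
$$\int_0^T\Big(\|V_\Lambda(x_1-x_2)G\|+\|V_\Lambda(y_1-y_2)G\|\Big)dt\le C\lambda M^2 .$$

A direct use of Hardy's inequality would cost a factor $1/\hbar$ instead of $\lambda$. The gain comes from the short duration of a collision. We treat the $x$ variables. The argument for the $y$ variables is identical, with the sign of the multiplier reversed.

### 6.1. A Two-Body Multiplier

In this section, let $z=x_1-x_2$ and $p=-i\hbar\nabla_z$. Set $u_0=\hbar\lambda$, and note that $u_0^2\ge\hbar$. Fix $\alpha\in C_c^\infty(\mathbb R^3)$ equal to $1$ on the unit ball. Fix also a unit vector $\nu$ and a function $\beta\in C_c^\infty$ supported in $\{|p|\le4,\ \nu\cdot p\ge1/2\}$. For $u\ge u_0$, define
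$$S=\beta(p/u)\,\alpha(z/u),\qquad r=\max(4\hbar/u,\,1/\Lambda),\qquad L=\log(Nu/u_0).$$

**Lemma 6.2.** *There is a self-adjoint operator $A$, acting only on $z$, with the following properties.*

1. *$\|A\|\le C$ and $\|[A,e^{i\zeta\cdot x_1}]\|\le C|\zeta|/\lambda$.*
2. *$i[h_1+h_2,A]\ge C^{-1}ru\,S^*V_\Lambda(z)^2S-C$.*
3. *There is a positive measure $\mu$ of mass at most $CL$ such that*
$$|A\phi|(k_1,k_2)\le C_n\iint|\phi(\xi_1-\sigma,\eta_1+s,\xi_2+\sigma,\eta_2-s)|\,\frac{u^3\,ds}{\langle us\rangle^n}\,\mu(d\sigma).$$

*Proof.* Let
$$J(s)=\int_0^1e^{-t+ist}\,dt=\frac{1-e^{-1+is}}{1-is}.$$
Then $|J(s)|$ is comparable to $\langle s\rangle^{-1}$. Its real and imaginary parts $J_1,J_2$ have Fourier support in $[-1,1]$. Let $\Theta_0$ be a primitive of $|J|^2$, and set
$$\Theta(z)=\Theta_0(\nu\cdot z/r)-\Theta_0(\nu\cdot z/u),\qquad A=S^*\Theta S .$$

*Property 1.* The function $\Theta$ is bounded. Only the factors $\beta(p/u)$ fail to commute with $e^{i\zeta\cdot x_1}$, and their commutators have norm at most $C\hbar|\zeta|/u\le C|\zeta|/\lambda$.

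*Property 2.* Let $\Phi=\frac{N-1}NV_\Lambda*\varrho$, so that $\|\nabla^2\Phi\|_\infty\le C$. Let $X=(x_1+x_2)/2$. Up to terms commuting with $A$,
$$\hbar(h_1+h_2)=p^2+\Phi_X(z),\qquad \Phi_X(z)=\Phi(X+z/2)+\Phi(X-z/2).$$

We first show that $\|[h_1+h_2,S]\|\le C$. For the kinetic part, this follows from $|p|\le4u$ on the support of $\beta(p/u)$ and from $\hbar\le u^2$. For the potential part, we use
$$|\Phi_X(z)-\Phi_X(z')|\le C|z-z'|\,(|z'|+|z-z'|).$$
The kernel of $\beta(p/u)$ decays rapidly on the scale $\hbar/u$, and $|z'|\le Cu$ on the support of $\alpha(z'/u)$. Schur's test then gives the bound $C\hbar^{-1}(\hbar/u)(u+\hbar/u)\le C$.

Next, writing $J_a$ for $J_a(\nu\cdot z/r)$, we have the exact identity
$$\frac i\hbar\big[p^2,\Theta_0(\nu\cdot z/r)\big]=\frac2r\sum_{a=1,2}J_a\,(\nu\cdot p)\,J_a .$$
Multiplication by $J_a$ changes $p$ by at most $\hbar/r\le u/4$. So on the range of $S$, the right-hand side is at least $\frac u{2r}|J(\nu\cdot z/r)|^2$. The same identity with $u$ in place of $r$ gives a form that is bounded by $C$ on the range of $S$.

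It remains to show that
$$\|V_\Lambda S\phi\|\le\frac Cr\,\|J(\nu\cdot z/r)S\phi\|.$$
If $r=1/\Lambda$, this follows from $|V_\Lambda|\le C|J|/r$. Otherwise we use $|V_\Lambda|\le C|J|\,(|z|^{-1}+r^{-1})$ and Hardy's inequality, noting that $JS\phi$ has momentum $|p|\le5u=20\hbar/r$.

*Property 3.* The Fourier transform of $|J|^2$ is Lipschitz and compactly supported. Hence that of $\Theta$, viewed as a function of $\nu\cdot z$, has $L^1$ norm at most $C(1+|\log(u/r)|)\le CL$. Expand $\alpha$ and $\Theta$ in the operators $e^{i\sigma\cdot z}$, and $\beta(p/u)$ in the operators $e^{2is\cdot p}$. By Section 3.1, these are the stated shifts, up to phases. Taking moduli gives the claim. $\square$

### 6.2. Proof of Proposition 6.1

**Step 1. One velocity scale.** Let $Q=\chi_1\chi_2A\chi_1\chi_2$ and $\mathcal Q=\mathbf W(Q)$. Then $|\langle\mathcal Q\rangle_t|\le CM^2$. We differentiate this expectation using (5.2), and expand each commutator in Wick contractions. Symmetrizing $Q$ changes neither $\mathcal Q$ nor the bounds below.

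*One-body terms.* We have $|\xi\cdot\nabla_\eta\chi|\le Cm$, and (4.10) applies to $\mu=\chi$. Hence $\|[h,\chi]\|_m\le C$. By Lemma 6.2(2), the term $d\Gamma(h)$ contributes at least
$$C^{-1}ru\,\|V_\Lambda SG\|^2-CM^2 .$$
By (4.6), $\|\chi(K_1-R)m^{-1/2}\|\le C$ and $\|\sqrt Ne\|\le C$. So these two terms contribute $O(M^2)$.

*Pair creation, one contraction.* One created particle is contracted with $Q$, and the other is not. We put the weight $d$ on the latter. By (4.3) and (4.9), the term is at most
$$C\langle\mathcal M^2\mathcal D\rangle_t^{1/2}\,\|\chi_1d_2^{-1/2}K_2\|\,\langle\mathcal M\rangle_t^{1/2}\le C\sqrt{M\log N}\,\langle\mathcal M^2\mathcal D\rangle_t^{1/2}.$$

*Pair creation, two contractions.* This term is a multiple of $\langle a^2\psi,QK_2\otimes\psi\rangle$. It is at most
$$C\langle\mathcal M\mathcal D\rangle_t^{1/2}\,\big\|\langle\eta_1\rangle^{3/2}\langle\xi_1\rangle^{-1/2}A\chi_1\chi_2K_2\big\| .$$
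Put $\bar u=\min(u,1)$. By Lemma 6.2(3) and (4.7),
$$|A\chi_1\chi_2K_2|\le C_n\,\frac{\bar u^3\langle\bar u\eta_1\rangle^{-n}}{\langle\xi_1+\xi_2\rangle^n\langle\eta_1+\eta_2\rangle^n}\int\frac{\mu(d\sigma)}{\langle\xi_1-\sigma\rangle\langle\hbar(\xi_1-\sigma)\rangle}.$$
Now $\int\langle\eta\rangle^3\bar u^6\langle\bar u\eta\rangle^{-2n}d\eta\le C$ for large $n$. By rearrangement,
$$\sup_\sigma\int\frac{d\xi}{\langle\xi\rangle\langle\xi-\sigma\rangle^2\langle\hbar(\xi-\sigma)\rangle^2}\le C\log N .$$
So this term is at most $CL\sqrt{\log N}\,\langle\mathcal M\mathcal D\rangle_t^{1/2}$.

*The cubic term.* Contractions of $Q$ with the newly created particle contain $\chi_2Y_\le$. This operator is $O(N^{-\infty})$ by (4.8), because $|\zeta|\le\lambda$ while $|k_2|\ge4\lambda$.

The remaining contractions combine into $Q_{13}Y_\le-Y_\le Q_{13}$. By (3.4), this is an integral of commutators of $Q$ with $e^{i\zeta\cdot x_1}$ and $e^{i\zeta\cdot y_1}$. By Lemma 6.2(1) and $|\nabla\chi|\le C/\lambda$, they have norm at most $C|\zeta|/\lambda$. They involve only frequencies $|k_1|,|k_3|\ge3\lambda$, where $m\ge1/2$. Minkowski's inequality, as in (4.11), gives
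$$\|Q_{13}Y_\le-Y_\le Q_{13}\|_m^2\le\frac C{N\hbar^2\lambda^2}\int\frac{\langle\xi/\lambda\rangle^{-4}}{\langle\xi\rangle^2m_0(\xi,0)}\,d\xi\le C\,\frac{\lambda+\ell^2}{N\hbar^2\lambda^2}\le C\theta^2 .$$
The cubic term therefore contributes $O(\theta M^{5/2})$.

The adjoint terms obey the same bounds. Integrating in time and using Proposition 5.1, we obtain
$$ru\int_0^T\|V_\Lambda SG\|^2dt\le CLM^{5/2}.\tag{6.1}$$

**Step 2. Summation.** Choose a smooth partition of unity
$$1=\beta_0(p/u_0)+\sum_{u\in2^{\mathbb N}u_0}\ \sum_\nu\beta_\nu(p/u).$$
Here $\beta_0$ is supported in $|p|\le2$, the vector $\nu$ runs over the six coordinate directions, and each $\beta_\nu$ is as in Section 6.1.

Hardy's inequality gives $\|V_\Lambda\beta_0(p/u_0)\|\le Cu_0/\hbar=C\lambda$. It also gives $\||z|^{-1}\beta_\nu(p/u)\,z\|\le C$, after commuting $z$ to the left. Hence
$$\big\|V_\Lambda\beta_\nu(p/u)\big(1-\alpha(z/u)\big)\big\|\le C/u .$$
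The sum of these bounds over $u$ is at most $C/u_0=C\theta\lambda$.

For the remaining pieces we use (6.1), with $ru=\max(4\hbar,u/\Lambda)$. There are $O(\log N)$ scales with $ru=4\hbar$, and the other scales form a geometrically decaying series. Thus
$$\int_0^T\|V_\Lambda G\|\,dt\le C\lambda M+CM^{5/4}(\log N)^{3/2}\hbar^{-1/2}\le C\lambda M^2,$$
because $\hbar^{-1/2}\le\lambda$. $\square$

# Part III. Mean-Field Limit

## 7. Consistency Estimates

**Lemma 7.1 (The quartic term).** *Let $w^{\rm h}=\chi_1\chi_2\,w\,\chi_1\chi_2$. Then*
$$N^{-1}\big\|q^{\otimes2}\tilde w\,q^{\otimes2}-w^{\rm h}\big\|_m\le C\theta .$$

*Proof.* Since $\chi\varphi=O(N^{-\infty})$, we have $q^{\otimes2}w^{\rm h}q^{\otimes2}=w^{\rm h}+O(N^{-\infty})$. It therefore suffices to bound $N^{-1}\|\tilde w-w^{\rm h}\|_m$.

By (4.8), $\|\bar w\|_m\le C(\hbar^{-1}+\ell^2)$. Hence $N^{-1}\|\bar w\otimes1\|_m\le C\ell^2/(N\hbar)=C\theta^2$.

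The operator $w-w^{\rm h}$ conserves $\eta_1$, $\eta_2$ and $\xi_1+\xi_2$. We fix these variables and view it as an integral operator in one variable of $\mathbb R^3$. Its kernel involves the four frequencies $k_1$, $k_1-\zeta$, $k_2$ and $k_2+\zeta$. We use the Fourier form of Hardy's inequality: the kernels
$$|\xi-\xi'|^{-2}|\xi'|^{-1}\qquad\text{and}\qquad|\xi|^{-1}|\xi-\xi'|^{-1}|\xi'|^{-1}$$
define bounded operators on $L^2(\mathbb R^3)$.

Suppose first that all four frequencies satisfy $\langle k\rangle\le4\ell$. By the first bound in (3.2), the weighted kernel is at most
$$\frac{C\ell^4}{|\zeta|}\Big(\frac1{\langle\xi_1\rangle\langle\xi_1-\zeta\rangle}+\frac1{\langle\xi_2\rangle\langle\xi_2+\zeta\rangle}\Big).$$
This part has norm at most $C\ell^4\le CN\theta$.

Otherwise, at most two of the four frequencies satisfy $\langle k\rangle\le\ell$. Indeed, if three did, then $|\zeta|\le2\ell$ and the fourth would satisfy $\langle k\rangle\le3\ell$. Let $k_*$ be the smallest of the four. On the support of the kernel of $w-w^{\rm h}$, we have $\langle k_*\rangle\le9\lambda$. So the product of the four factors $m^{-1/2}$ is at most
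$$C\big(1+\ell^2\langle k_*\rangle^{-2}\big)\le C\lambda\langle k_*\rangle^{-1}.$$
By the second bound in (3.2) and Hardy's inequality, this part has norm at most $C\lambda/\hbar=CN\theta$. $\square$

**Lemma 7.2 (Removal of the cutoff).** *Let $\Psi^\Lambda_N$ solve $i\partial_t\Psi_N^\Lambda=L_N\Psi_N^\Lambda$ with datum $\varphi(0)^{\otimes N}$. Then $\|\Psi_N-\Psi_N^\Lambda\|\le C/N$.*

*Proof.* Let $\mathsf T$ be the kinetic part of $H_N$, acting on the $x$ variables. By Hardy's inequality,
$$\|(H_N-\mathsf T)\Psi\|\le\tfrac12\|\mathsf T\Psi\|+CN^2\hbar^{-2}\|\Psi\|.$$
The norm $\|H_N\Psi_N\|$ is conserved, and it is initially at most $CN/\hbar$. Hence
$$\|(1-\Delta_{x_1})\Psi_N\|\le CN^2\hbar^{-4}\le CN^5 .$$
The same bound holds in the $y$ variables. Since $\|V-V_\Lambda\|_{L^2}\le C\Lambda^{-1/2}$ and $H^2(\mathbb R^3)\subset L^\infty$, Duhamel's formula bounds the difference by $CN\hbar^{-1}N^5\Lambda^{-1/2}\le C/N$. $\square$

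## 8. Proofs of Theorem 3.1 and Theorem 2.1

*Proof of Theorem 3.1.* We have $\mathcal I_0\Omega=\varphi(0)^{\otimes N}$. By (3.3), (5.2) and Duhamel's formula,
$$\|\Psi_N^\Lambda(t)-\mathcal I_t\psi(t)\|\le\int_0^T\big\|\big(\mathcal L_N-d\Gamma(h)-\mathcal V\big)\psi\big\|\,dt+O(N^{-\infty}).$$
By Proposition 5.1, we may replace $\psi$ by $P\psi$ on the right-hand side, and conversely, at the cost of $O(N^{-\infty})$. There are four contributions.

*The factors $s_j$.* By (3.6), they differ from $1$ by at most $C\ell^2M/N$. The operators they multiply have norm at most $C\lambda M^{3/2}$ on the range of $P$. This follows from (4.5), Lemma 4.3 and the bound
$$\|K_2\|_m^2\le C(\hbar^{-1}+\ell^4)\le C\lambda^2 .$$
Their contribution is at most $C\theta M^{5/2}/\lambda$.

*The cubic remainder.* By Lemma 4.3, $\|Y_0-Y_\le\|_m\le C\theta$. By (4.5), this term and its adjoint contribute at most $C\theta M^{3/2}$.

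*The quartic term, apart from hard collisions.* By Lemma 7.1 and (4.5), it contributes at most $C\theta M^2$.

*Hard collisions.* By (4.3),
$$N^{-1}\|\mathbf W(w^{\rm h})\psi\|\le\frac{CM}{N\hbar}\Big(\|V_\Lambda(x_1-x_2)G\|+\|V_\Lambda(y_1-y_2)G\|\Big)+O(N^{-\infty}).$$
By Proposition 6.1, the time integral of the right-hand side is at most $CM^3\lambda/(N\hbar)=C\theta M^3$.

Adding these bounds and applying Lemma 7.2 proves the theorem. $\square$

*Proof of Theorem 2.1.* By (3.6), at most $2\ell^2M$ particles of $\mathcal I_t\psi$ lie in the range of $q$. By symmetry,
$$\|q_1\mathcal I_t\psi\|^2\le2\ell^2M/N\le2\theta^3M .$$
Theorem 3.1 then gives $\|q_1\Psi_N\|\le C\theta M^3$. Since $1-\Pi^{\otimes j}\le\sum_{i\le j}q_i$, it follows that
$$\|(1-\Pi^{\otimes j})\Psi_N\|\le C\sqrt j\,\theta M^3 .$$

Let $O$ be a bounded operator acting on $x_1,\dots,x_j$. Then
$$\operatorname{Tr}(O\rho_{N:j})=\langle\Psi_N,O\Psi_N\rangle,\qquad \Pi^{\otimes j}O\,\Pi^{\otimes j}=\operatorname{Tr}(O\gamma^{\otimes j})\,\Pi^{\otimes j}.$$
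Therefore
$$\big|\operatorname{Tr}O(\rho_{N:j}-\gamma^{\otimes j})\big|\le C\|O\|\sqrt j\,\theta M^3 .$$
Taking the supremum over $\|O\|\le1$ gives (2.1).

For (2.2), write $v=-i\nabla_\eta$. On $\mathfrak h$ we have $x=X+\hbar\eta/2$ and $p=v+\hbar\xi/2$. The operators $\sigma\cdot X+s\cdot v$ and $\sigma\cdot\eta+s\cdot\xi$ commute, so
$$\operatorname{Tr}\big(\gamma\,e^{i(\sigma\cdot x+s\cdot p)}\big)=\big\langle\varphi,\,e^{i(\sigma\cdot X+s\cdot v)}e^{i\hbar(\sigma\cdot\eta+s\cdot\xi)/2}\varphi\big\rangle .$$
Dropping the last exponential costs at most $C\hbar(|\sigma|+|s|)$. What remains is $\iint g^2e^{i(\sigma\cdot X+s\cdot v)}\,dX\,dv$. Together with (2.1) for $j=1$, this proves (2.2). $\square$
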